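\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Percolation of Gaussian zero sets]{Percolation of zero sets of Gaussian random fields in arbitrary codimension}
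\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large scale connectivity of the zero set of a Gaussian random field $X:\R^d\to\R^k$ with independent, smooth, stationary components, whose covariances decay at some polynomial rate. We prove that if the zero set has dimension $d-k\ge2$, then almost surely it has an unbounded connected component, and so does the zero set of every $\mathcal C^1$-small perturbation of $X$. Neither isotropy nor positivity of the covariance is assumed. The case $k=1$ contains Sarnak's conjecture on monochromatic random waves.

We also prove that a positive fraction of the expected volume of a random real complete intersection in $\RP^d$, of dimension at least two, lies in components whose diameter stays bounded below as the degree grows.

Both results follow from a theorem on Gaussian sections of a vector bundle with nonzero top Stiefel--Whitney class. Its proof combines a covering argument, Menger's theorem and an iteration of the Gaussian isoperimetric inequality.
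\end{abstract}

\maketitle

\subsection*{Keywords} Random geometry $\cdot$ Smooth random fields $\cdot$ Percolation $\cdot$ Complete intersections $\cdot$ Transversality $\cdot$ Gaussian isoperimetry.

\tableofcontents

\section{Introduction}

\subsection{Overview}
The zero set of a nondegenerate smooth Gaussian random field (GRF) $X:\R^d\to\R^k$ is almost surely a submanifold of dimension $d-k$. Much is known about its compact pieces. Lerario and Stecconi \cite{LS} developed a framework in which the probabilities of differential topological events, read on a compact set, pass to the limit along with the covariance. Local arguments of this kind describe the number and the shapes of the small components of random hypersurfaces and complete intersections \cite{NS,SW,GW}.

They leave a basic question unanswered: is a random zero set made only of small components? For $k=1$ one can approach it through the excursion sets $\{X>u\}$, which are monotone in $X$ and in $u$, so that the methods of percolation theory apply. For $k\ge2$ this structure is not available. We are not aware of any earlier theorem giving an unbounded component for a centered stationary GRF in codimension $k\ge 2$.

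In this paper we answer the question in every codimension, for zero sets of dimension at least two. Theorem \ref{thm:euclid} treats stationary fields and Theorem \ref{thm:proj} treats random real algebraic varieties. Both are consequences of Theorem \ref{thm:bundle}, which turns the nonvanishing of a characteristic class into a lower bound for connection probabilities.

\subsection{Zero sets of stationary fields}
All Gaussian fields below are centered and almost surely smooth. We denote by $B(x,r)$ the open ball and by $\bar B(x,r)$ the closed one.

\begin{thm}[Unbounded components]\label{thm:euclid}
Let $1\le k\le d-2$. Let $X=(X^1,\dots,X^k):\R^d\to\R^k$ be a stationary GRF with independent components, none of them identically zero. Assume that for some $C,\alpha>0$
\begin{equation}\label{eq:decay}
|\E\{X^i(x)X^i(0)\}|\le C(1+|x|)^{-\alpha},\qquad x\in\R^d,\quad i=1,\dots,k.
\end{equation}
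Let $Z^\infty$ be the union of the unbounded components of $X^{-1}(0)$. There exist $\e,c>0$ such that the following hold.
\begin{enumerate}[$(1)$]
\item Almost surely, for every smooth $\f:\R^d\to\R^k$ with $|\f|\le\e$ and $|\nabla\f|\le\e$ everywhere, the zero set of $X+\f$ has an unbounded component.
\item $\P\{Z^\infty\cap B(0,r)=\emptyset\}\le\exp(-r^c)$ for every $r\ge1/c$.
\item As $R\to\infty$, the ratio $\vol_{d-k}(Z^\infty\cap B(0,R))/R^d$ converges almost surely to a positive constant.
\end{enumerate}
\end{thm}

\begin{example}
The components can be Bargmann--Fock fields, with covariance $e^{-|x|^2/2}$. They can also be monochromatic random waves, whose covariance is the Fourier transform of the uniform measure on $S^{d-1}$; it changes sign and decays like $|x|^{-(d-1)/2}$. For instance, the nodal surface of a complex monochromatic wave in $\R^4$ has an unbounded component.
\end{example}

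The closest earlier result is due to Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV}. They found an unbounded component when $k=1$ and $d\ge3$, for isotropic fields obtained by convolving white noise with a nonnegative, rapidly decaying kernel. In that setting they also prove finer statements, such as percolation in thick slabs. Sarnak conjectured that, for the scalar monochromatic wave in dimension $d\ge3$, the level sets near zero have an unbounded component in $\R^3\subset\R^d$ (see \cite[Section 1.2]{DRRV}). Rivera \cite{Rivera} proved this for large $d$. Our hypotheses are inherited by restrictions to subspaces, so the conjecture is the special case of part (1) in which $k=1$ and $\f$ is constant.

\begin{remark}
The condition $d-k\ge2$ cannot be dropped. For $d=k$ the zero set is discrete. For $d=2$ and $k=1$, the nodal lines of the Bargmann--Fock field are all bounded \cite{Alexander,BG}; see \cite{MRV} for planar fields whose covariance changes sign. We do not decide the case of curves with $d=k+1\ge3$, where simulations in $\R^3$ indicate that infinite lines exist \cite{VV,ODFP}. We also do not address uniqueness of the unbounded component, for which see \cite{Severo} when $k=1$.
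\end{remark}

\subsection{Random complete intersections}
We give $\RP^d$ its round metric. Let $Z_D\subset\RP^d$ be the common zero set of $k$ independent random forms of degree $D$, all drawn from one of the following ensembles:
\begin{itemize}
\item \emph{Kostlan polynomials}, with covariance $\langle x,y\rangle^D$; in this case we put $n=\sqrt D$;
\item \emph{random spherical harmonics}, that is, standard Gaussian elements of the space of harmonics of degree $D$ with the $L^2(S^d)$ scalar product; in this case we put $n=D$.
\end{itemize}
The length $1/n$ is the scale of the components seen by the local theory.

\begin{thm}[Macroscopic components]\label{thm:proj}
Let $1\le k\le d-2$. There exists $c>0$ such that, for all large $D$, the union $Z_D^\infty$ of the components of $Z_D$ of diameter at least $c$ satisfies
\[
\P\{Z_D^\infty\cap B(x,r/n)=\emptyset\}\le\exp(-r^c),\qquad x\in\RP^d,\quad 1/c\le r\le cn,
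\]
and
\[
\E\{\vol_{d-k}(Z_D^\infty)\}\ge c\,\E\{\vol_{d-k}(Z_D)\}.
\]
\end{thm}

By a union bound, with probability tending to one, $Z_D^\infty$ meets every ball of radius $2(\log D)^{2/c}/n$.

\subsection{Percolation from a characteristic class}\label{sec:setting}
Fix a closed connected Riemannian manifold $M$ of dimension $d$. Fix also two Euclidean vector bundles $F,E$ over $M$ with metric connections, where $E$ has rank $k$, and a smooth bundle map $\Pi:F\to E$. On a first reading one can take $F=E$ and $\Pi=\mathrm{id}$; the extra generality is needed only for even degrees in Theorem \ref{thm:proj}.

Let $M_n$ be $M$ with all lengths multiplied by $n\ge1$. Distances, derivatives and norms refer to $M_n$, and the norm of a tensor is its maximum on unit vectors.

\begin{defi}[Admissible family]\label{def:adm}
Let $W_n$ be Gaussian sections of $F$, indexed by an unbounded set of values of $n$. The family is \emph{admissible} if there are $C_1\ge1$ and $\alpha>0$ such that, for all large $n$ and all $x,y\in M_n$:
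\begin{enumerate}[label=(A\arabic*)]
\item $|\E\{\nabla^aW_n(x)\otimes\nabla^bW_n(y)\}|\le C_1(1+\dist(x,y))^{-\alpha}$ for $0\le a,b\le3$;
\item the covariance matrix of $(\Pi W_n(x),\nabla(\Pi W_n)(x))$, in orthonormal frames, has all its eigenvalues at least $1/C_1$.
\end{enumerate}
\end{defi}

For a section $g$ we write $|g|_m(x)=\max_{a\le m}|\nabla^ag(x)|$. For a section $Y$ of $E$ we measure transversality by
\[
\tau_Y(x)=\max\{|Y(x)|,\ \sigma(\nabla Y(x))\},\qquad\text{where}\quad \sigma(A)=\min_{|\xi|=1}|A^*\xi|.
\]
Note that $|\tau_Y-\tau_{Y'}|\le|Y-Y'|_1$. Given $\e,L>0$, the \emph{stable set} of a $\mathcal C^2$ section $g$ of $F$ is
\[
\cZ(g)=\big\{y:\ |\Pi g(y)|\le2\e,\ \text{ and }\ \tau_{\Pi g}\ge9\e,\ |g|_2\le L+1\ \text{ on }B(y,1)\big\}.
\]
It is a neighborhood of the part of the zero set of $\Pi g$ that is uniformly transverse. By a \emph{continuum} we mean a compact connected set.

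\begin{thm}[Stiefel--Whitney criterion]\label{thm:bundle}
Assume that $1\le k\le d-2$ and that $w_k(E)\ne0$ in $H^k(M;\Z/2)$. Let $(W_n)$ be admissible. There exist $\e,L,c,r_*,n_*>0$ with the following property. For all $n\ge n_*$ and $r\in[r_*,n]$ there is a point $x\in M_n$ such that, with probability at least $1-\exp(-r^c)$, the set $\cZ(W_n)$ contains a continuum of diameter at least $cn$ that meets $\bar B(x,r)$.
\end{thm}

The condition $w_k(E)\neq0$ alone forces one long component, which might pass near any given point with vanishing probability. The content of the theorem is that $r$ can be chosen independently of $n$.

The proof has two parts. First, a homologically nontrivial zero set of dimension at least two cannot be split into small pieces by a set whose components are small. So a minimal cut, together with the rare places where transversality is poor, contains a long connected set. By Menger's theorem, many disjoint long paths pass through this set. Second, such a family of paths is hard to destroy, because a Cameron--Martin perturbation is large only on a few balls. If the conclusion failed at every point, repeated use of Gaussian isoperimetry would show that such families are unlikely at every scale. To obtain Theorems \ref{thm:euclid} and \ref{thm:proj}, we twist the given field slowly into a section of a nontrivial bundle.

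Several ingredients are classical. The covering argument is that of Lusternik and Schnirelmann, combined with the nerve construction familiar from Urysohn widths \cite{Gromov}. The relation between disjoint paths and robustness of percolation events goes back to \cite{ACCFR}. The trees of Section \ref{sec:trees} are a standard renormalization device, which we use in the manner of R\'ath \cite{Rath}. Sheffield and Yadin \cite{SY} used topological arguments to find long paths in a discrete model of codimension two.

\section{Preliminaries}

Unless stated otherwise, we work in the setting of Section \ref{sec:setting}. The letters $C,c$ denote positive constants independent of $n$ and $r$. We take $n$ so large that balls of radius at most $10$ in $M_n$ are convex and uniformly close to Euclidean balls. We will use without comment that a $\delta$-separated set has at most $C(R/\delta)^d$ points in a ball of radius $R\ge\delta$. We fix $C_0\ge1$ such that $|\Pi g|_2\le C_0|g|_2$ for all $g$ and $n$.

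\subsection{Gaussian inequalities}
We regard $W=W_n$ as a Gaussian element of the separable Banach space of $\mathcal C^2$ sections of $F$, with Cameron--Martin space $\cH$. For $\f\in\cH$ and a continuous linear functional $\ell$ we have $|\ell(\f)|\le\|\f\|_\cH\Var(\ell(W))^{1/2}$. Let $\Phi$ be the standard normal distribution function. We need the following results.
\begin{enumerate}[label=(G\arabic*)]
\item \emph{Isoperimetry} \cite{Borell}. If $U$ is open and $\P\{W\in U\}\ge\Phi(a)$, then for every $u>0$
\[
\P\{W+\f\in U\text{ for some }\f\in\cH\text{ with }\|\f\|_\cH\le u\}\ge\Phi(a+u).
\]
\item \emph{Borell--TIS inequality} \cite[Theorem 2.1.1]{AT}. If $S$ is the supremum of a bounded centered Gaussian process with variances at most $s^2$, then $\P\{S\ge\E S+t\}\le e^{-t^2/2s^2}$ for $t>0$.
\item \emph{Local bound} \cite[Section 2.5]{LS}. The expected $\mathcal C^2$ norm of a GRF on a disk is at most a constant times the square root of the $\mathcal C^{3,3}$ norm of its covariance. Thus (A1) gives $\E\{\sup_{B(z,3)}|W|_2\}\le C$.
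\item \emph{Limit probabilities} \cite[Section 1.2]{LS}. Let $X_n,X$ be GRFs on $\R^d$, and assume that the covariances of the $X_n$ converge to that of $X$, with all derivatives, locally uniformly. Then $\limsup\P\{X_n\in A\}\le\P\{X\in A\}$ for every set $A$ that is closed for locally uniform $\mathcal C^2$ convergence.
\end{enumerate}

A \emph{test functional at $x$} is a functional $g\mapsto\langle\nabla^ag(x)(v_1,\dots,v_a),\xi\rangle$, with $a\le2$ and unit vectors $v_i,\xi$. The number $|g|_2(x)$ is the maximum of the test functionals at $x$, and (A1) bounds their covariances.

\begin{lemma}\label{lem:CM}
Put $\beta=2+2d/\alpha$. Let $u\ge1$, $0<\eta\le1$ and $\|\f\|_\cH\le u$. Then the set $\{|\f|_2>\eta\}$ is covered by at most $C(u/\eta)^\beta$ balls of radius one.
\end{lemma}

\begin{proof}
Put $R=(2C_1u^2/\eta^2)^{1/\alpha}$ and take a maximal $R$-separated subset $x_1,\dots,x_m$ of the set in question. Choose test functionals $\ell_i$ at $x_i$ with $\ell_i(\f)>\eta$. By (A1),
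\[
m^2\eta^2\le u^2\Var\Big(\sum_i\ell_i(W)\Big)\le u^2\big(C_1m+C_1m^2R^{-\alpha}\big)=C_1u^2m+\tfrac12m^2\eta^2.
\]
Hence $m\le2C_1u^2/\eta^2$. The balls $B(x_i,R)$ cover the set, and each of them is covered by $CR^d$ unit balls.
\end{proof}

\subsection{Stable sets}\label{sec:stable}
If $g_i\to g$ in $\mathcal C^2$ and $y_i\in\cZ(g_i)$ tend to $y$, then $y\in\cZ(g)$. Moreover, continua in a compact set form a compact space for the Hausdorff distance. Therefore the event in Theorem \ref{thm:bundle} is closed in $\mathcal C^2$.

We will also use the \emph{boundary bumping} property. If a continuum $\Gamma$ contains a point $y$ of an open ball $B$ and is not contained in $B$, then the component of $y$ in $\Gamma\cap\bar B$ meets $\partial B$.

The next lemma passes from stable sets to actual zeros.

\begin{lemma}\label{lem:retract}
Let $g$ be a smooth $\R^k$-valued map on a complete Riemannian manifold. Let $\Gamma$ be a set such that, for every $y\in\Gamma$, we have $|g(y)|\le3\e$ and $\tau_g\ge8\e$ on $B(y,1)$. Then there is a continuous map $\Gamma\to g^{-1}(0)$ that moves each point by at most $3/8$.
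\end{lemma}

\begin{proof}
For $y\in\Gamma$ solve $\dot y_t=-A_t^*(A_tA_t^*)^{-1}g(y)$ with $y_0=y$, where $A_t=\nabla g(y_t)$. Then $g(y_t)=(1-t)g(y)$. As long as $t\le1$ and $y_t\in B(y,1)$ we have $|g(y_t)|<8\e$, hence $\sigma(A_t)\ge8\e$ and $|\dot y_t|\le3/8$. So the solution exists up to $t=1$, and $y\mapsto y_1$ is the required map.
\end{proof}

\subsection{A covering lemma}
Fix $\rho>0$ smaller than a quarter of the injectivity radius of $M$. The following lemma is the only place where the topological hypotheses of Theorem \ref{thm:bundle} are used.

\begin{lemma}\label{lem:cover}
Assume $d-k\ge2$ and $w_k(E)\ne0$. Let $Y$ be a continuous section of $E$ whose zero set is contained in the union of two open sets $U,V\subset M_n$. Then $U$ or $V$ has a component of diameter greater than $\rho n$.
\end{lemma}

\begin{proof}
Suppose not. Choose a point $p_a$ in each component $U_a$ of $U$, and a point $q_b$ in each component $V_b$ of $V$. Let $G$ be the bipartite graph with an edge $ab$ whenever $U_a\cap V_b\ne\emptyset$. A partition of unity on $U\cup V$ subordinate to $\{U,V\}$ defines a map $U\cup V\to G$. Map $G$ to $M_n$ by sending the vertices to the chosen points and the edge $ab$ to the minimizing geodesic from $p_a$ to $q_b$.

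The composition moves points by at most $3\rho n$, so it is homotopic to the inclusion of $U\cup V$ in $M_n$. Since it factors through a graph, every cohomology class of $M$ of degree at least two vanishes on $U\cup V$.

By Poincar\'e duality there is $\omega\in H^{d-k}(M;\Z/2)$ with $w_k(E)\smile\omega\ne0$. The class $\omega$ vanishes on $U\cup V$. The class $w_k(E)$ vanishes on the open set $\{Y\ne0\}$, where $E$ has a nowhere zero section. These two open sets cover $M$, so the product is zero, a contradiction.
\end{proof}

\subsection{Trees}\label{sec:trees}
Let $\cN$ be a maximal $1$-separated subset of $M_n$, and let $\lambda\ge20$. A \emph{$0$-tree} is a set consisting of one point of $\cN$. For $h\ge1$, an \emph{$h$-tree} is a union $T=T'\cup T''$ of two $(h-1)$-trees such that
\[
\dist(T',T'')\ge\lambda^h,\qquad\diam T\le2\lambda^{h+1}.
\]
An $h$-tree has $2^h$ points. For $h'\le h$ it is a disjoint union of $2^{h-h'}$ trees of depth $h'$. A \emph{chain} is a finite sequence in $\cN$ whose consecutive points are at distance less than $4$.

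\begin{lemma}\label{lem:tree}
The following hold.
\begin{enumerate}[$(1)$]
\item There is $\Lambda=\Lambda(\lambda)$ such that each point lies in at most $\Lambda^{2^h}$ trees of depth $h$.
\item If $z$ belongs to a tree $T$, then
\[
\sum_{z'\in T\setminus\{z\}}\dist(z,z')^{-\alpha}\le\sum_{i\ge1}2^{i-1}\lambda^{-\alpha i}.
\]
\item Color the points of a chain with two colors. If two of them are at distance at least $\lambda^{h+1}$, then the chain contains a monochromatic $h$-tree.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_h$ be the largest number of $h$-trees through a point. Then $t_0=1$ and $t_h\le C\lambda^{(h+1)d}t_{h-1}^2$. Thus $2^{-h}\log t_h\le\sum_{i\ge1}2^{-i}\log(C\lambda^{(i+1)d})$, which gives (1). For (2), the other points of $T$ fall into groups indexed by $i\ge 1$, where the $i$-th group has $2^{i-1}$ points at distance at least $\lambda^i$ from $z$.

For (3), let $z$ be a point of the chain at distance at least $\lambda^{h+1}$ from another one. We show by induction that the chain contains a monochromatic $h$-tree in $\bar B(z,\lambda^{h+1})$. This is clear for $h=0$. For $h\ge1$, choose points $z_0,z_1,z_2$ of the chain with $\dist(z,z_i)\in[4i\lambda^h,4i\lambda^h+4]$. Their mutual distances are at least $3\lambda^h$. By induction each ball $\bar B(z_i,\lambda^h)$ contains a monochromatic $(h-1)$-tree. Two of these have the same color, and their union is the required tree.
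\end{proof}

\section{Proof of Theorem \ref{thm:bundle}}

Write $W=W_n$ and $Y=\Pi W$. Let $h_*$ be the largest integer with $\lambda^{h_*+1}\le\rho n/2$. We call $z\in\cN$ \emph{good} if
\[
|W|_2\le L\quad\text{and}\quad\tau_Y\ge10\e\qquad\text{on }B(z,3),
\]
and \emph{bad} otherwise.

\subsection{Bad points are sparse}

\begin{prop}\label{prop:bad}
There are $\lambda\ge20$, $L\ge1$ and $\e\in(0,1)$ such that the probability that some $h_*$-tree consists of bad points tends to zero as $n\to\infty$.
\end{prop}

\begin{proof}
Let $T$ be a tree and choose any points $x_z\in B(z,3)$, for $z\in T$. The bound in Lemma \ref{lem:tree}(2) tends to zero as $\lambda\to\infty$. By (A1), (A2) and diagonal dominance, we can therefore fix $\lambda$ so that, for all such choices:
\begin{enumerate}[(a)]
\item $\Var\big(\sum_{z\in T}\ell_z(W)\big)\le C|T|$ for all test functionals $\ell_z$ at $x_z$;
\item the covariance matrix of $(Y(x_z),\nabla Y(x_z))_{z\in T}$ has all its eigenvalues at least $1/(2C_1)$.
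\end{enumerate}

Fix an $h_*$-tree $T$. If all its points are bad, one of the following two events occurs.

\emph{At least half of the points satisfy $\sup_{B(z,3)}|W|_2>L$.} Then the sum $\sum_{z\in T}\sup_{B(z,3)}|W|_2$ is at least $L|T|/2$. This sum is the supremum of a Gaussian process with variances at most $C|T|$, by (a), and its mean is at most $C|T|$, by (G3). By (G2), for large $L$ this event has probability at most $\exp(-cL^2|T|)$.

\emph{There is $T'\subset T$ with $|T'|\ge|T|/2$ such that, for every $z\in T'$, we have $|W|_2\le L$ on $B(z,3)$ and $\tau_Y<10\e$ somewhere in $B(z,3)$.} Fix in each ball $B(z,3)$ an $(\e/L)$-net with at most $C(L/\e)^d$ points. The function $\tau_Y$ is $CL$-Lipschitz on $B(z,3)$ for $z\in T'$. So at some point $x_z$ of the net, the pair $(Y(x_z),\nabla Y(x_z))$ belongs to
\[
\Sigma=\{(y,A)\in\R^k\times\R^{k\times d}:\ |y|\le C\e,\ \sigma(A)\le C\e,\ |A|\le CL\}.
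\]
If $\sigma(A)\le C\e$, then some row of $A$ is within $C\sqrt k\,\e$ of the span of the other $k-1$ rows. Hence $\Sigma$ has volume at most $CL^{kd}\e^k\e^{d-k+1}=CL^{kd}\e^{d+1}$. By (b), the joint density of the pairs indexed by $T'$ is at most $C^{|T'|}$. Summing over the net points and over $T'$, we see that for small $\e$ this event has probability at most
\[
2^{|T|}\big(CL^{kd+d}\e\big)^{|T|/2}.
\]

Choose first $L$ and then $\e$ so that both bounds are at most $(2\Lambda)^{-|T|}$. By Lemma \ref{lem:tree}(1), the probability in the statement is at most $Cn^d\,2^{-2^{h_*}}$. This tends to zero, since $2^{h_*}$ grows like a power of $n$.
\end{proof}

From now on $\lambda,L,\e$ are fixed.

\subsection{A tree of long paths}
The next statement is deterministic.

\begin{prop}\label{prop:comb}
There is a constant $\Delta$ such that the following holds for large $n$. If no $h_*$-tree consists of bad points, then there are an $h_*$-tree $T$ and continuous paths $\gamma_z$, for $z\in T$, such that:
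\begin{enumerate}[(i)]
\item $\gamma_z$ meets $B(z,2)$ and has diameter at least $\rho n/5$;
\item $|Y|\le\e$ on $\gamma_z$, while $\tau_Y\ge10\e$ and $|W|_2\le L$ on the open $1$-neighborhood of $\gamma_z$;
\item each ball of radius $2$ meets $\gamma_z$ for at most $\Delta$ values of $z$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\delta=\e/(2C_0L)$ and fix a maximal $\delta$-separated subset of $M_n$. Let $G$ be the set of its points $w$ such that $B(w,\delta)$ contains a zero of $Y$ lying in $B(z,1)$ for some good $z\in\cN$. For each $w\in G$ choose such a point $z$ and call it $z(w)$. Then $B(w,\delta)\subset B(z(w),2)$, and $|Y|\le\e$ on $B(w,\delta)$.

We make $G$ a graph by joining two points when their $\delta$-balls intersect. A path in $G$ gives a continuous path through its vertices, contained in the union of their $\delta$-balls. Such a path satisfies (ii).

Cover $M_n$ by balls $B(x_i,\rho n/5)$, $i=1,\dots,q$, with $q$ independent of $n$. Let $\cC_i\subset G$ be a set of minimum cardinality meeting every path of $G$ from $B(x_i,\rho n/5)$ to the complement of $B(x_i,2\rho n/5)$. By Menger's theorem \cite[Theorem 3.3.1]{Diestel}, there are $|\cC_i|$ such paths with pairwise disjoint vertex sets. Each of them contains exactly one point of $\cC_i$, and each point of $\cC_i$ lies on one of them.

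Put $\cC=\bigcup_i\cC_i$. Call $z\in\cN$ a \emph{cut point} if $z=z(w)$ for some $w\in\cC$. Define
\[
U=\bigcup_{w\in G\setminus\cC}B(w,\delta),\qquad V=\bigcup_{z\text{ bad or a cut point}}B(z,2).
\]
These open sets cover the zero set of $Y$. Indeed, a zero lies in $B(z,1)$ for some $z\in\cN$. If $z$ is bad, the zero is in $V$. Otherwise it lies in $B(w,\delta)$ for some $w\in G$, and this ball is contained in $U$ or in $V$.

A component of $G\setminus\cC$ that meets $B(x_i,\rho n/5)$ is contained in $B(x_i,2\rho n/5)$. Hence the components of $U$ have diameter at most $4\rho n/5+1\le\rho n$. By Lemma \ref{lem:cover}, the set $V$ has a component of diameter greater than $\rho n$. So there is a chain of bad points and cut points, two of which are at distance at least $\rho n-4\ge\lambda^{h_*+1}$. By Lemma \ref{lem:tree}(3) and the hypothesis, some $h_*$-tree $T$ consists of cut points.

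For $z\in T$ choose $i$ and $w\in\cC_i$ with $z(w)=z$, and let $\gamma_z$ be the path through $w$ in the $i$-th family. Property (i) is clear. Different points of $T$ give different points $w$, so each vertex of $G$ is used by $\gamma_z$ for at most $q$ values of $z$. A ball of radius $3$ contains at most $C\delta^{-d}$ vertices, and (iii) follows.
\end{proof}

\subsection{Iterating the isoperimetric inequality}
Let $r\ge r_*$ and $\kappa\in(0,1)$, where $r_*$ and $\kappa$ will be chosen shortly. For $j\ge0$ put
\[
r_j=r^{2^j},\qquad u_j=2^jr^\kappa,\qquad\eta_j=2^{-j}\e/C_0.
\]
Lemma \ref{lem:CM} and property (iii) give a constant $C_2\ge1$ with the following property. If $\|\f\|_\cH\le u_j$, then the set $\{|\f|_2>\eta_{j+1}\}$ meets the $1$-neighborhoods of at most
\begin{equation}\label{eq:N}
N_j=C_2(4^jr^\kappa)^\beta
\end{equation}
of the paths in Proposition \ref{prop:comb}. Define
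\[
h_0=0,\qquad h_{j+1}=h_j+\lfloor\log_2N_j\rfloor+1.
\]
There is $C_3\ge1$, independent of $j,\kappa,r$, such that
\[
\log\big(2\lambda^{h_{j+1}+1}\big)\le C_3(j+1)(j+1+\kappa\log r)\le C_32^j(4+\kappa\log r).
\]
We take $\kappa=1/(4C_3)$ and require $\log r_*\ge16C_3$. Then
\begin{equation}\label{eq:size}
2\lambda^{h_{j+1}+1}\le\sqrt{r_j}\qquad\text{for all }j\ge0.
\end{equation}

For $z\in\cN$, let $\cA_0(z)$ be the set of $\mathcal C^2$ sections $g$ such that $\cZ(g)$ contains a continuum of diameter at least $\rho n/5$ meeting $\bar B(z,r)$. Define recursively
\begin{align*}
\cA_j^*(z)&=\{g:\ g+\f\in\cA_j(z)\text{ for every }\f\in\cH\text{ with }\|\f\|_\cH\le u_j\},\\
\cA_{j+1}(z)&=\bigcup_{z'\in\cN\cap B(z,r_{j+1})}\cA_j^*(z').
\end{align*}
The set $\cA_0(z)$ is closed, by Section \ref{sec:stable}, and therefore all these sets are closed.

\begin{lemma}\label{lem:prob}
Let $r_*$ be large enough. If $\P\{W\in\cA_0(z)\}\le1-\exp(-r^\kappa)$ for all $z\in\cN$, then $\P\{W\in\cA_j(z)\}\le1/2$ for all $z\in\cN$ and $j\ge1$.
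\end{lemma}

\begin{proof}
Recall that $\Phi(-t)\le e^{-t^2/2}$ for $t\ge0$. If $r^\kappa\ge8$, then $\Phi(-r^\kappa/2)\le\exp(-r^\kappa)\le1/2$. Thus, by hypothesis if $j=0$ and by induction if $j\ge1$, the complement of $\cA_j(z)$ has probability at least $\Phi(-r^\kappa/2)$. Applying (G1) to this complement gives
\[
\P\{W\in\cA_j^*(z)\}\le\Phi(r^\kappa/2-u_j)\le\exp(-4^jr^{2\kappa}/8).
\]
Hence $\P\{W\in\cA_{j+1}(z)\}\le Cr^{d2^{j+1}}\exp(-4^jr^{2\kappa}/8)$. For large $r_*$ this is at most $1/2$, for all $j$ at once.
\end{proof}

The next lemma is again deterministic.

\begin{lemma}\label{lem:game}
Fix a realization of $W$. Let $z\in\cN$, and let $T\subset B(z,r_j/2)$ be an $h_j$-tree with paths $(\gamma_t)_{t\in T}$ satisfying {\rm(i)--(iii)}. Let $g$ be a $\mathcal C^2$ section such that $|g-W|_2\le\eta_j$ on the $1$-neighborhoods of all these paths. Then $g\in\cA_j(z)$.
\end{lemma}

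\begin{proof}
For $j=0$ there is a single path. By (i) it meets $B(z,r)$ and has diameter at least $\rho n/5$. On its $1$-neighborhood we have $|\Pi g-Y|_1\le\e$ and $|g-W|_2\le1$. So by (ii) it lies in $\cZ(g)$.

Assume the statement for $j$, and let $T,z,g$ satisfy the hypotheses for $j+1$. Pick $z'\in T$. By \eqref{eq:size} we have $T\subset B(z',r_j/2)$. It is enough to prove that $g\in\cA_j^*(z')$.

Let $\|\f\|_\cH\le u_j$. The tree $T$ is a disjoint union of $2^{h_{j+1}-h_j}>N_j$ trees of depth $h_j$. By the property defining \eqref{eq:N}, one of them, say $T'$, is such that $|\f|_2\le\eta_{j+1}$ on the $1$-neighborhoods of all its paths. On those neighborhoods
\[
|g+\f-W|_2\le2\eta_{j+1}=\eta_j.
\]
The induction hypothesis, applied to $T'$, gives $g+\f\in\cA_j(z')$, as required.
\end{proof}

\subsection{Conclusion of the proof}
Let $r_*\le r\le n$, and let $J\ge1$ be the least index with $r_J>2\diam M_n$. Then $r_{J-1}\le Cn$, so \eqref{eq:size} gives $\lambda^{h_J+1}\le\sqrt{Cn}$. Hence $h_J\le h_*$ as soon as $n$ exceeds a constant independent of $r$.

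By Propositions \ref{prop:bad} and \ref{prop:comb}, for large $n$ there is, with probability at least $3/4$, an $h_*$-tree with paths satisfying (i)--(iii). It contains an $h_J$-tree, which lies in $B(z,r_J/2)=M_n$ for every $z\in\cN$. Lemma \ref{lem:game} with $g=W$ yields
\[
\P\{W\in\cA_J(z)\}\ge3/4.
\]
So the hypothesis of Lemma \ref{lem:prob} fails: some $x\in\cN$ satisfies $\P\{W\in\cA_0(x)\}>1-\exp(-r^\kappa)$. This proves Theorem \ref{thm:bundle}, with $c=\min\{\kappa,\rho/5\}$. \qed

\section{Proof of Theorems \ref{thm:euclid} and \ref{thm:proj}}

We begin with an observation that is used to check (A1) in both proofs.

\begin{remark}\label{rem:interp}
On a unit ball, or on a product of two unit balls, we have the interpolation inequality
\[
\|f\|_{\mathcal C^m}\le C_m\|f\|_{\mathcal C^0}^{1/2}\|f\|_{\mathcal C^{2m}}^{1/2}.
\]
Suppose that a covariance is bounded by $C(1+\dist)^{-\alpha}$ and that its derivatives of each order are uniformly bounded. It follows that its derivatives of each order are $O((1+\dist)^{-\alpha/2})$.
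\end{remark}

\subsection{Proof of Theorem \ref{thm:euclid}}
Let $K(x)=\E\{X(x)X(0)^T\}$, which is a diagonal matrix. Since $X$ is smooth and stationary, all derivatives of $K$ are bounded. By Remark \ref{rem:interp} they all decay polynomially.

The vector $(X(0),\nabla X(0))$ is nondegenerate. Indeed, the components are independent, and $X^i(0)$ has positive variance and is independent of $\nabla X^i(0)$. If $\partial_vX^i(0)$ had zero variance for some $v\ne0$, then $K_{ii}$ would be a positive constant on the line $\R v$, contradicting \eqref{eq:decay}.

\emph{Twisting the field.} Let $M=\R^d/\Z^d$. For $v\in\Z^d$ put
\[
s(v)=\operatorname{diag}\big((-1)^{v_1},\dots,(-1)^{v_k}\big).
\]
Let $F=E$ be the flat bundle whose sections over $M_n=\R^d/n\Z^d$ are the maps $g:\R^d\to\R^k$ with $g(x+nv)=s(v)g(x)$, and let $\Pi=\mathrm{id}$. This bundle is a sum of $k$ line bundles, and $w_k(E)=t_1\cdots t_k\ne0$, where $t_1,\dots,t_d$ is the standard basis of $H^1(M;\Z/2)$.

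Choose $\chi\in\mathcal C_c^\infty(\R^d)$ with $\sum_{v\in\Z^d}\chi(x-v)^2=1$, and define
\[
W_n(x)=\sum_{v\in\Z^d}\chi(x/n-v)\,s(v)\,X(x-nv).
\]
This is a Gaussian section of $E$, with covariance
\begin{equation}\label{eq:cov}
\sum_{v,w\in\Z^d}\chi(x/n-v)\,\chi(y/n-w)\,s(v)\,K\big(x-y-n(v-w)\big)\,s(w).
\end{equation}
The number of nonzero terms is bounded, and $|x-y-n(v-w)|$ is at least the distance between $x$ and $y$ in $M_n$. This gives (A1).

Now let $x_n\in\R^d$ be any sequence, and let $x-x_n$ and $y-x_n$ range over a bounded set. The terms of \eqref{eq:cov} with $v\ne w$ tend to zero with all derivatives. Since $K$ is diagonal, we have $s(v)Ks(v)=K$, so the remaining terms add up to
\[
K(x-y)\sum_v\chi(x/n-v)\,\chi(y/n-v).
\]
The last sum tends to $1$ with all derivatives. Thus the covariance of $W_n(x_n+\cdot)$ converges to that of $X$ in the sense of (G4). As the sequence $x_n$ is arbitrary, this also proves (A2) for large $n$.

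\emph{Passing to the limit.} Take $\e,L,c,r_*$ from Theorem \ref{thm:bundle}, and define $\cZ(g)$ for maps $g:\R^d\to\R^k$ by the same formula. For $m>r\ge r_*$, let $A_{r,m}$ be the set of $g$ such that $\cZ(g)\cap\bar B(0,m)$ contains a continuum meeting both $\bar B(0,r)$ and $\partial B(0,m)$. This set is closed for locally uniform $\mathcal C^2$ convergence.

Let $x_n\in\R^d$ be lifts of the points given by Theorem \ref{thm:bundle}. By boundary bumping, for large $n$ the event in that theorem implies $W_n(x_n+\cdot)\in A_{r,m}$. Then (G4) gives
\[
\P\{X\in A_{r,m}\}\ge1-\exp(-r^c).
\]
The sets $A_{r,m}$ decrease with $m$, so their intersection satisfies the same bound.

On this intersection, choose for each integer $m>r$ a point $y_m\in\bar B(0,r)$ joined to $\partial B(0,m)$ by a continuum in $\cZ(X)$. Let $y$ be a limit point of the $y_m$. By boundary bumping and Hausdorff compactness, $y$ is joined in $\cZ(X)$ to every large sphere. Therefore
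\begin{equation}\label{eq:stable}
\P\{\cZ(X)\text{ has an unbounded component meeting }\bar B(0,r)\}\ge1-\exp(-r^c).
\end{equation}

\emph{The three assertions.} Letting $r\to\infty$ in \eqref{eq:stable}, we see that $\cZ(X)$ almost surely has an unbounded component $\Gamma$. If $|\f|_1\le\e$ everywhere, then Lemma \ref{lem:retract} applies to $g=X+\f$ and $\Gamma$. The image of $\Gamma$ is an unbounded connected set of zeros, which proves (1). The same argument with $\f=0$, together with \eqref{eq:stable}, proves (2) after decreasing $c$.

Finally, $0$ is almost surely a regular value of $X$, by the probabilistic transversality theorem of \cite{LS}. The $(d-k)$-volume on $Z^\infty$ is a stationary random measure. Its intensity is finite by the Kac--Rice formula, and positive because $Z^\infty\ne\emptyset$ almost surely. Since $K$ tends to zero at infinity, $X$ is ergodic, and (3) follows from the ergodic theorem. \qed

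\subsection{Proof of Theorem \ref{thm:proj}}
Let $X:S^d\to\R^k$ be the map given by the $k$ forms, normalized so that each component has unit variance. Its law is invariant under $O(d+1)$, and $X(-x)=(-1)^DX(x)$. We take $M=\RP^d$ and use the metric of $M_n$.

In normal coordinates, the covariance of a component converges with all derivatives to the Bargmann--Fock covariance in the Kostlan case, and to the monochromatic one for spherical harmonics (see \cite[Section 2]{NS}). By invariance and the Cauchy--Schwarz inequality, its derivatives of each order are uniformly bounded on $S^d\times S^d$. For the same reason $(X(x),\nabla X(x))$ is uniformly nondegenerate for large $D$.

In terms of the distance $t$ in $M_n$, the covariance is at most $e^{-t^2/2}$ in absolute value in the Kostlan case. For spherical harmonics it is at most $C(1+t)^{-(d-1)/2}$, by the classical bound on Jacobi polynomials \cite[Theorem 7.32.2]{Szego}. By Remark \ref{rem:interp}, the field $X$ satisfies the estimates (A1) and (A2).

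Let $E$ be the sum of $k$ copies of the nontrivial line bundle on $\RP^d$. Its sections are the odd maps $S^d\to\R^k$, and $w_k(E)\ne0$. We distinguish two cases.
\begin{itemize}
\item If $D$ is odd, take $F=E$, $\Pi=\mathrm{id}$ and $W_n=X$.
\item If $D$ is even, let $F$ be the trivial bundle with fiber $(\R^k)^{d+1}$. Let $W_n=(X_0,\dots,X_d)$ consist of independent copies of $X$, and put
\[
\Pi W_n(x)=\sum_{i=0}^dx_iX_i(x),\qquad x\in S^d.
\]
The derivatives of the coordinates $x_i$ are $O(1/n)$ and $\sum_ix_i^2=1$. So the covariance of the $1$-jet of $\Pi W_n$ differs from that of $X$ by $O(1/n)$.
\end{itemize}
In each case the family is admissible. Let $\e,L,c,r_*$ and $p\in S^d$ be the constants and a lift of the point given by Theorem \ref{thm:bundle}. Put $X_*=X$ if $D$ is odd, and $X_*=\sum_ip_iX_i$ if $D$ is even. Then $X_*$ has the law of $X$, and
\begin{equation}\label{eq:freeze}
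|X_*-\Pi W_n|_1(x)\le C\,\frac{1+\dist(x,p)}{n}\,|W_n|_2(x).
\end{equation}

Fix a small constant $c'\in(0,c/2)$ and let $r_*\le r\le c'n/2$. By Theorem \ref{thm:bundle} and boundary bumping, with probability at least $1-\exp(-r^c)$ there is a continuum
\[
\Gamma\subset\cZ(W_n)\cap\bar B(p,c'n)
\]
that meets both $\bar B(p,r)$ and $\partial B(p,c'n)$. On its $1$-neighborhood we have $|W_n|_2\le L+1$. If $c'$ is small enough and $n$ is large, the right side of \eqref{eq:freeze} is at most $\e$ there.

Lemma \ref{lem:retract} now gives a connected set of zeros of $X_*$ that meets $B(p,r+1)$ and has diameter at least $c'n/4$. By invariance, the resulting probability bound holds for $X$ at every point. Returning to the round metric and adjusting $c$, we obtain the first assertion.

For the second, take $r=r_*$ and work again in $M_n$. Let $y\in B(p,r_*+1)$ be the image of a point of $\Gamma\cap\bar B(p,r_*)$ under the map of Lemma \ref{lem:retract}. Then $\sigma(\nabla X_*(y))\ge8\e$, and $|X_*|_2\le C(L+1)$ on $B(y,1/2)$. By the implicit function theorem, the component of $y$ has volume bounded below by a positive constant inside $B(y,1/2)$. By invariance,
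\[
\E\{\vol_{d-k}(Z_D^\infty\cap B(x,r_*+2))\}\ge c''>0\qquad\text{for every }x\in M_n.
\]
Integrating in $x$ gives $\E\{\vol_{d-k}(Z_D^\infty)\}\ge cn^d$. On the other hand, the Kac--Rice formula with (A1) and (A2) gives $\E\{\vol_{d-k}(Z_D)\}\le Cn^d$. The ratio of these two volumes does not change under rescaling, and the proof is complete. \qed

\end{document}
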